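\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
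\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Ranks of modular Jacobians]{On Kato's Euler system and the\\ Mordell--Weil ranks of modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that there is an absolute constant $C$ such that, for every congruence subgroup $\Gamma$ of level $N$, the Jacobian of the modular curve $X_\Gamma$ has Mordell--Weil rank at most $C\cdot\varphi(N)\cdot{\rm genus}(X_\Gamma)$ over $\QQ(\mu_N)$. We also prove that $J_1(N)$ has rank at most $C\cdot\dim J_1(N)$ over $\QQ$, for every $N$. These bounds are unconditional. They follow from congruences, modulo a large divisor of $N$, between weight two and a non-central critical twist in higher weight, and from an Euler system bound that is valid at every prime and for every residual representation.
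\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of the main results}

Burns, Sakamoto and Sano \cite{bss} show that, under suitable hypotheses, Kato's Euler system determines all higher Fitting ideals of the strict Selmer group of an elliptic curve over an abelian field. Their results apply in any rank, but they give no numerical bound on the rank. Indeed, as soon as the rank exceeds one the bottom zeta element vanishes, and the description involves derivative classes at primes whose size is not controlled.

In this article we use Kato's Euler system to obtain such bounds for all modular curves. For a congruence subgroup $\Gamma$ of $\SL_2(\ZZ)$ of level $N$, write $J_\Gamma$ for the Jacobian of the standard model of $X_\Gamma$ over $\QQ(\mu_N)$. We shall prove that there is an absolute constant $C$ such that
\begin{equation}\label{intro1} \rank J_\Gamma(\QQ(\mu_N))\le C\cdot\varphi(N)\cdot\dim J_\Gamma \end{equation}
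for every $\Gamma$, and
\begin{equation}\label{intro2} \rank J_1(N)(\QQ)\le C\cdot\dim J_1(N) \end{equation}
for every $N$. For example, (\ref{intro1}) says that the twists of the weight two forms on $\Gamma_0(N)$ by the characters modulo $N$ have bounded average algebraic rank. Both inequalities follow from a bound on Selmer coranks for an arbitrary modular curve over an arbitrary abelian field (see Theorem \ref{main} and Corollary \ref{main cor}).

Bounds of this shape are known for \emph{analytic} ranks in several families. For $J_0(q)$ with $q$ prime they are due to Brumer \cite{brumer}, under the Riemann Hypothesis, and to Kowalski and Michel \cite{km} unconditionally. For the twists of a fixed form by characters of prime modulus see \cite{six}. The theorems of Kolyvagin, Logachev and Kato convert such information into algebraic information only for forms of analytic rank at most one. The recent announcements on the Birch and Swinnerton-Dyer Conjecture that are reported in \cite[\S1.7]{xu} concern elliptic curves over $\QQ$, and we do not use them. A direct descent involves class groups of fields whose degree can be exponential in the genus. Algebraic bounds that are linear in the genus were obtained by Ellenberg \cite{ellenberg} in fixed pro-$p$ towers, by Iwasawa theory.

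The proof has three parts. In \S\ref{sec euler} we prove an Euler system bound with an explicit error term (Theorem \ref{es}). We must apply it to all newforms of a given level at the primes dividing that level, so the standard hypotheses of \cite{bss} on the image of Galois are not available.

In \S\ref{sec weight} we apply this bound in a fixed weight $k\ge 6$ at the critical point $s=1$, where no $L$-value vanishes. Combining it with integral $p$-adic Hodge theory and an estimate for a determinant of modular symbols, we show that the relevant Galois cohomology groups have total order at most $N^{O(\nu)}$, where $\nu$ is the degree of the modular curve over the $j$-line (Theorem \ref{weight}).

Finally, in \S\ref{sec jac}, we find a lattice in the weight $k$ local system whose reduction modulo a divisor $m$ of $N$ contains the constant sheaf. A Mordell--Weil group of rank $r$ then gives $m^r\le N^{O(\nu)}$. We show that over $\QQ(\mu_N)$ one can always take $\log(2m)\gg\log N$.

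Two of the ideas have clear precedents. Coates, Liang and Sujatha \cite{cls} bound Selmer coranks of CM elliptic curves by the archimedean size of a congruent non-central $L$-value. The use of tame auxiliary primes, patched by an ultrafilter, to remove large image hypotheses appears in \cite{openai} and was developed by Fan and Wan and by Xu (see \cite{xu}); patched Euler systems go back to Sweeting \cite{sweeting}. Remark \ref{es rem} explains why we need a further variant.

We also record what is not proved. For $J_0(N)$ over $\QQ$ the method gives only $O(\dim J_0(N)\cdot\log N)$, which exceeds the expected order of magnitude by a logarithm. The constant $C$ is large and we do not compute it. In particular, we do not prove that the average ranks in (\ref{intro1}) and (\ref{intro2}) tend to zero.

\subsection{Some general notation}

For a finite set of primes $\Sigma$ we write $G_\Sigma$ for the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma\cup\{\infty\}$. If $\Sigma$ is the set of prime divisors of $N$ we write $G_N$, and $G_{F,N}$ for the analogous group over a number field $F$. We write $I_v$ for an inertia group at $v$ and $\Fr_v$ for an arithmetic Frobenius element. The superscripts $\pm$ denote eigenspaces for complex conjugation. The characteristic ideal of a torsion module $M$ over a regular local ring is $\ch(M)$. For duality theorems and Euler characteristic formulas we refer to \cite{nsw}.

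\section{Euler systems with arbitrary residual image}\label{sec euler}

\subsection{Notation and hypotheses}

Let $p$ be any prime. Fix a finite extension $K$ of $\QQ_p$, with valuation ring $\cO$, uniformizer $\varpi$ and residue field $\Bbbk$, and a finite set of primes $\Sigma$ that contains $p$. Let $T$ be a free $\cO$-module of rank two with a continuous action of $G_\Sigma$. Set $V:=T\otimes_\cO K$ and $W:=\Hom_\cO(T,\cO(1))$. We assume the following.
\begin{itemize}
\item[(H$_1$)] $V$ is absolutely irreducible and odd;
\item[(H$_2$)] there is an element $\tau$ of $\Gal(\overline\QQ/\QQ^{\rm ab})$ whose eigenvalues $\alpha^{\pm1}$ on $V$ are not roots of unity;
\item[(H$_3$)] $H^2(G_\Sigma,V)$ vanishes.
\end{itemize}
For each prime $v$ set $P_v(X):=\det(1-\Fr_vX\mid V(-1)_{I_v})$. By global duality the hypotheses imply that $H^1(G_\Sigma,V)$ has dimension one, and that $H^0(\QQ_v,W)=0$ and $P_v(1)\ne0$ for $v$ in $\Sigma$.

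By an \emph{Euler system} we mean a family of classes $z_r\in H^1(\QQ(\mu_r),T)$, unramified outside $\Sigma$ and $r$, such that the corestriction of $z_{r\ell}$ is $P_\ell(\Fr_\ell^{-1})z_r$. Here $r$ and $r\ell$ run over square-free products of primes outside some finite set containing $\Sigma$.

\subsection{Statement of the main result}

\begin{theorem}\label{es} Assume (H$_1$), (H$_2$) and (H$_3$). If $(z_r)_r$ is an Euler system and $z_1$ is not torsion, then
\[ \len_\cO H^2(G_\Sigma,T)\le \len_\cO\bigl(H^1(G_\Sigma,T)/\cO z_1\bigr)+\ord_\varpi\Bigl(2\prod_{v\in\Sigma}P_v(1)\Bigr).\]
\end{theorem}

\begin{remark}\label{es rem} The closest results are those of Xu \cite{xu} and of Sakamoto and Kurihara \cite{sk}, which treat Euler systems of any rank. They assume that $p$ is odd, and either that $T/\varpi$ is irreducible or that a $\mu$-invariant vanishes. We need to allow $p=2$, reducible $T/\varpi$ and complex multiplication together, and so we give a full proof.
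\end{remark}

We are free to enlarge $K$. We may therefore assume that $\alpha\in\cO$ and that the constituents of $W/\varpi$ are absolutely irreducible. Replacing $\tau$ by a power, we also assume that $\tau$ fixes the $p^2$-th roots of the primes in $\Sigma$, and that $\tau$ is the $p$-th power of an element of $\Gal(\overline\QQ/\QQ^{\rm ab})$ that acts trivially on $T/\varpi$.

The plan is to extend the quotient of the two sides of Theorem \ref{es} to a meromorphic function on a space of tame characters, and to show that this function has no poles.

\subsection{Patched cohomology}

Fix a non-principal ultrafilter on the natural numbers. Limits in $n$ and the phrase `almost all $n$' refer to it. Let $\bG$ be the group of all sequences in $\Gal(\overline\QQ/\QQ)$. It acts on $T$ through the limit, and we regard $\tau$ as a constant sequence.

\begin{definition} An \emph{auxiliary prime} $\fq$ is a sequence of primes $\ell_n$, at which the Euler system is defined, that tends to $1$ in $\ZZ_p$, together with elements $\sigma_\fq=(\sigma_n)$ and $\phi_\fq=(\phi_n)$ of $\bG$. Here $\sigma_n$ lifts a generator of tame inertia at a place above $\ell_n$, and $\phi_n$ is a Frobenius element at that place that fixes $\mu_{\ell_n}$. We require that $\det(\phi_\fq-1\mid V)\neq0$.
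\end{definition}

The maximal $p$-quotients of the groups $\Gal(\QQ(\mu_{\ell_n})^+/\QQ)$ give, in the limit, a homomorphism $\chi_\fq:\bG\to\ZZ_p$ with $\chi_\fq(\sigma_\fq)=1$. Let $Q$ be a finite set of auxiliary primes whose $n$-th terms are distinct, and let $Q_n$ be the set of these terms. Set
\[ R_Q:=\cO[[t_\fq:\fq\in Q]],\qquad \chi(g):=\prod_{\fq\in Q}(1+t_\fq)^{\chi_\fq(g)}.\]
For an $R_Q$-module $M$ set $T_M:=T\otimes M(\chi^{-1})$ and $W_M:=W\otimes M(\chi)$.

A finite subquotient $A$ of such a module is a $G_{\Sigma\cup Q_n}$-module for almost all $n$. We write $H^i_Q(A)$ for the ultraproduct of the groups $H^i(G_{\Sigma\cup Q_n},A)$. These have bounded order, so $H^i_Q(A)$ is finite. We define local cohomology in the same way, and pass to compact and discrete modules by taking limits. Long exact sequences, reciprocity and Poitou--Tate duality are inherited from finite level. The modules $\bH^i_Q:=H^i_Q(T_{R_Q})$ are finitely generated, by induction on the variables and the topological form of Nakayama's Lemma.

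A class in $H^1_Q(A)$ is represented by a cocycle $\bG\to A$ obtained as a limit of cocycles at finite level, and it vanishes if and only if this cocycle is a coboundary. We only use cocycles of this kind. If $A$ is finite there are finitely many of them. Since $\ell_n$ tends to $1$, the local cohomology at $\fq$ is that of the two commuting operators $\sigma_\fq$ and $\phi_\fq$. In particular, every cocycle $y$ satisfies
\begin{equation}\label{comm} (\phi_\fq-1)y(\sigma_\fq)=(\sigma_\fq-1)y(\phi_\fq).\end{equation}
Suppose that $\sigma_\fq$ acts trivially on $A$. Then $y$ comes from $Q\setminus\{\fq\}$ if and only if $y(\sigma_\fq)=0$. If $\xi$ is a cocycle for the Kummer dual of $A$ with $\xi(\sigma_\fq)=0$, then the local pairing of $\xi$ and $y$ at $\fq$ is a unit multiple of $\langle\xi(\phi_\fq),y(\sigma_\fq)\rangle$.

\begin{lemma}\label{cheb} Suppose that $g\in\bG$ fixes $\mu_{p^\infty}$ and that $\det(g-1\mid V)\ne0$. Then there is an auxiliary prime $\fq$, disjoint from $Q$, such that $\phi_\fq$ and $g$ have the same image in $G_\Sigma$, under $\chi$, and under every cocycle for $Q$.
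\end{lemma}

\begin{proof} There are finitely many number fields of degree at most $n$ that are unramified outside $\Sigma\cup Q_n$. By Chebotarev's Theorem we can choose $\phi_n$ to agree with $g_n$ on their compositum.\end{proof}

We say that such a prime $\fq$ `has Frobenius $g$'.

\subsection{The denominators}

By Shapiro's Lemma, the Euler system gives a class $z_Q$ in $\bH^1_Q$. Let $e_\infty$ generate the Fitting ideal of $H^2(\RR,T)$. It divides $2$, because $V$ is odd. We set
\[ e_Q:=e_\infty\prod_{v\in\Sigma}P_v(\chi(\Fr_v)^{-1}),\qquad \mathfrak c_Q:=e_Q\cdot\ch(\bH^1_Q/R_Qz_Q)\cdot\ch(\bH^2_Q)^{-1},\]
and write $\delta_Q\in R_Q$ for the denominator of $\mathfrak c_Q$ in lowest terms. Theorem \ref{es} will follow if $\delta_\emptyset$ is a unit.

\begin{lemma}\label{spec} The fractional ideal $\mathfrak c_Q$ is well defined and $\delta_Q(0)\ne0$. If $Q'=Q\cup\{\fq\}$, then $\delta_Q$ divides $\delta_{Q'}|_{t_\fq=0}$.
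\end{lemma}

\begin{proof} We argue by induction on $\#Q$. Set $R:=R_Q$, $t:=t_\fq$ and $P:=\det(1-\phi_\fq\mid T_R)$, so that $P(0)\ne0$. The localization sequence gives $H^1_{Q'}(T_R)=\bH^1_Q$ and an exact sequence
\[ 0\to\bH^2_Q\to H^2_{Q'}(T_R)\to T_R/(\phi_\fq-1)\to0.\]
The class $z_{Q'}$ specializes to $Pz_Q$. There are also exact sequences
\[ 0\to\bH^i_{Q'}/t\to H^i_{Q'}(T_R)\to\bH^{i+1}_{Q'}[t]\to0,\]
and neither $\bH^1_{Q'}$ nor $\bH^3_{Q'}=H^3(\RR,T)\otimes R_{Q'}$ has $t$-torsion.

If $M/t$ is $R$-torsion, then $M$ is torsion and $\ch(M)|_{t=0}=\ch(M/t)\ch(M[t])^{-1}$. With $\mathfrak b:=\ch(\bH^2_{Q'}[t])$ we obtain
\begin{align*} \ch(\bH^2_{Q'})|_{t=0}&=P\cdot\ch(\bH^2_Q)\cdot\mathfrak b^{-1},\\
\ch(\bH^1_{Q'}/R_{Q'}z_{Q'})|_{t=0}&=P\cdot\ch(\bH^1_Q/Rz_Q)\cdot\mathfrak b^{-1}.\end{align*}
Hence $\mathfrak c_{Q'}$ specializes to $\mathfrak c_Q$, and $\ch(\bH^2_{Q'})$ does not vanish at the origin.
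\end{proof}

\subsection{Preliminary observations}

A \emph{point} of $Q$ is a continuous $\cO$-algebra homomorphism $x:R_Q\to B$, where $B$ is either the valuation ring of a finite extension of $K$ or the ring $\Bbbk[[u]]$. We write $u$ for a uniformizer of $B$, $L$ for its fraction field, and $T_x$, $W_x$ for $T_B$, $W_B$. We call $x$ \emph{ramified} if $Q$ is non-empty and no $x(t_\fq)$ is zero. We call $x$ \emph{generic} if it is a ramified surjection onto $\Bbbk[[u]]$ and $x(\chi(\Fr_v))\ne1$ for all $v\in\Sigma$.

If $x$ has characteristic zero, we define two spaces.
\begin{itemize}
\item $\cY(x)\subseteq H^1_Q(W_x)\otimes L$ consists of the classes that are unramified at every $v\in\Sigma$, including $p$.
\item $\cX(x)\subseteq H^1_Q(T_x)\otimes L$ consists of the classes that are orthogonal to the unramified local classes of $W_x\otimes L$ at every $v\in\Sigma$.
\end{itemize}
If $x$ is generic and $U$ is a subquotient of $W/\varpi$, set $U_x:=U\otimes B(\chi)$ and $U'_x:=\Hom_B(U_x,B(1))$. Since $x(\chi(\Fr_v))$ is transcendental over $\Bbbk$, neither module has local invariants at any $v\in\Sigma$. We again define two spaces.
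\begin{itemize}
\item $\cY(U,x)\subseteq H^1_Q(U_x)\otimes L$ consists of the classes that vanish at every $v\in\Sigma$.
\item $\cX(U,x)\subseteq H^1_Q(U_x')\otimes L$ consists of the classes that vanish at $\infty$.
\end{itemize}

At a ramified point the local cohomology at each $\fq\in Q$ is torsion. The Greenberg--Wiles formula therefore gives, at ramified and generic points respectively,
\begin{equation}\label{gw}\begin{split} \dim\cX(x)-\dim\cY(x)&=1,\\ \dim\cX(U,x)-\dim\cY(U,x)&=\dim U-\dim H^0(\RR,\Hom_\Bbbk(U,\Bbbk(1)))\ge0.\end{split}\end{equation}

Let $\bK$ be the subgroup of $\bG$ that acts trivially on $T$ and $\mu_{p^\infty}$ and lies in $\ker\chi$.

\begin{lemma}\label{span} Let $x$ be ramified. Let $A$ be $T_x$ or $W_x$ in characteristic zero, and $U_x$ or $U_x'$ with $U$ irreducible in characteristic $p$. A non-zero class in $H^1_Q(A)\otimes L$ restricts to a homomorphism on $\bK$ whose image spans $A\otimes L$.
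\end{lemma}

\begin{proof} For $\fq\in Q$ the element $\sigma_\fq$ is central in $\bG/\bK$ and acts as a scalar different from $1$. Hence $H^1(\bG/\bK,A\otimes L)=0$, and the span is a non-zero subrepresentation of an irreducible representation.\end{proof}

\begin{lemma}\label{supp}\
\begin{itemize}
\item[(i)] If $x$ is a ramified point of characteristic zero and $x(\delta_Q)=0$, then $\cY(x)\ne0$.
\item[(ii)] If $x$ is generic and $\varpi$ divides $\delta_Q$, then $\cY(U,x)\ne0$ for some constituent $U$ of $W/\varpi$.
\end{itemize}
\end{lemma}

\begin{proof} Set $R:=R_Q$, and let $Z\subseteq\bH^2_Q$ be the submodule of everywhere locally trivial classes. The local $H^2$ at $\fq\in Q$ is killed by the coprime elements $t_\fq$ and $\det(\phi_\fq-1\mid T_R)$. At $v\in\Sigma$ it is the module of Frobenius coinvariants of $T(-1)_{I_v}\otimes R(\chi^{-1})$. Its characteristic ideal is $P_v(\chi(\Fr_v)^{-1})$ times a power of $\varpi$, and this power is trivial if $\chi(\Fr_v)\ne1$. At $\infty$ the characteristic ideal is $(e_\infty)$. In both cases it follows that $x$ lies in the support of $Z$.

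After extending scalars we may assume that $x$ is surjective, with kernel $\mathfrak p$ say. Set $D:=W_{R^\vee}$, where $R^\vee$ is the Pontryagin dual, so that $D[\mathfrak p]=W_x\otimes L/B$. By Poitou--Tate duality there are locally trivial classes $y$ in $H^1_Q(D)[\mathfrak p]$ that are killed by no fixed power of $u$. Fix $\fq\in Q$. The cocycle
\[ g\mapsto t_\fq\, y(g)-(g-1)y(\sigma_\fq)\]
represents $t_\fq y$ and depends $R$-linearly on the class of $y$ alone. It therefore takes values in $D[\mathfrak p]$.

In case (i), $D[\mathfrak p]$ is a direct summand of $D$ as an $I_v$-module, so these cocycles are unramified at each $v\in\Sigma$. In case (ii), the kernel of $H^1(\QQ_v,D[\mathfrak p])\to H^1(\QQ_v,D)$ is a quotient of $H^0(\QQ_v,D/D[\mathfrak p])$. It is thus killed by $\det(\Fr_v-1\mid W_R)$, which does not lie in $\mathfrak p$. Passing to Tate modules, we find that $\cY(x)$, respectively $\cY(W/\varpi,x)$, is non-zero. Claim (ii) now follows by d\'evissage, since there are no local invariants.
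\end{proof}

\begin{lemma}\label{limit} Let $x_j$ be $B$-valued points that converge to $x$, and let $A$ stand for one of $T$, $W$, $U$ and $U'$. Suppose that $A_x$ has no non-zero $\bG$-invariants.
\begin{itemize}
\item[(i)] Let $\cY_j\subseteq H^1_Q(A_{x_j})\otimes L$ be subspaces of dimension at least $h$. After passing to a subsequence, there are $A_{x_j}$-valued cocycles $y_j^1,\dots,y_j^h$ with classes in $\cY_j$ that converge to cocycles whose classes in $H^1_Q(A_x)\otimes L$ are linearly independent.
\item[(ii)] If $v\in\Sigma$ and $H^0(\QQ_v,A_x)=0$, then one power of $u$ kills the torsion of $H^1(\QQ_v,A_{x_j})$ for all large $j$.
\end{itemize}
\end{lemma}

\begin{proof} Some power $u^c$ kills $H^0(\bG,A_x\otimes L/B)$. For large $j$ we have $A_{x_j}/u^{c+1}=A_x/u^{c+1}$. Hence $u^c$ also kills $H^0(\bG,A_{x_j}\otimes L/B)$, which is the torsion of $H^1_Q(A_{x_j})$. The same argument proves claim (ii).

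Choose the $y_j^i$ with classes in $\cY_j$ that form part of a basis of $H^1_Q(A_{x_j})$ modulo torsion. A diagonal argument gives limits $y^i$. Suppose that $\sum b_iy^i$ is torsion, with $b_i\in B$ and some $b_i$ a unit. Then, for large $j$, the class of $u^c\sum b_iy^i_j$ vanishes modulo $u^{c+1}$ and so is divisible by $u^{c+1}$. This contradicts the choice of the $y^i_j$.
\end{proof}

The local conditions that define $\cY(x)$, $\cY(U,x)$ and $\cX(U,x)$ pass to such limits. Indeed, $H^1(I_v,W_x)$ is independent of $x$ and has finite torsion, claim (ii) applies to $\cY(U,x)$, and $H^1(\RR,U'_x)$ is independent of $x$ and $B$-free.

\subsection{Poles in characteristic $p$}

\begin{proposition}\label{charp} There is a set $Q$ for which $\varpi$ does not divide $\delta_Q$.
\end{proposition}

\begin{proof} We first show that generic points exist. For $v\in\Sigma$ choose $g\in\Gal(\overline\QQ/\QQ^{\rm ab})$ that moves $v^{1/p^2}$. The number $\det(g\tau^i-1\mid V)$ has the form $2-a\alpha^i-b\alpha^{-i}$, and so is non-zero for some $i$. A prime $\fq$ with Frobenius $g\tau^i$ has $\chi_\fq(\Fr_v)\ne0$, because $v$ is not a $p^2$-th power modulo $\ell_n$. Take one such prime for each $v$, and send the variables to $u,u^{1+p},u^{1+2p},\dots$. This point is generic, since the units $1+u^{1+ip}$ are multiplicatively independent over $\ZZ_p$.

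Now choose $Q$ and a generic point $x$ that minimize $\sum_U\dim\cY(U,x)$, where $U$ runs over the constituents of $W/\varpi$. By Lemma \ref{supp}(ii) it is enough to show that the minimum is zero. Suppose that $\cY(U,x)$ contains a class $y\ne0$. By (\ref{gw}), $\cX(U,x)$ contains a class $\xi\ne0$. Fix $\fq_1\in Q$ and set $\lambda:=1+x(t_{\fq_1})$.

We claim that $\langle\xi(g),y(g)\rangle\ne0$ for some $g\in\bK$. If not, then
\[ \langle\xi(g),y(g')\rangle+\langle\xi(g'),y(g)\rangle=0\quad\text{for all }g,g'\in\bK.\]
Conjugating $g'$ by $\sigma_{\fq_1}$ multiplies the two terms by $\lambda$ and $\lambda^{-1}$. As $\lambda^2\ne1$, each term vanishes identically, which contradicts Lemma \ref{span}.

Fix such an element $g$. Adjoin a prime $\fq_0$ with Frobenius $\sigma_{\fq_1}\tau$. Then adjoin a prime $\fq$ with Frobenius $g\sigma_{\fq_0}^a\tau$, where $a\in\{0,1\}$ is chosen so that $\chi_{\fq_0}(\phi_\fq)$ is a unit. Write $\phi:=\phi_\fq$ and $\sigma:=\sigma_\fq$. Cocycles in characteristic $p$ vanish at $\tau$, which is the $p$-th power of an element that acts trivially. Hence the bilinear form
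\begin{equation}\label{form} \cX(U,x)\times\cY(U,x)\to L,\qquad(\xi,y)\mapsto\langle\xi(\phi),y(\phi)\rangle\end{equation}
is not zero.

Extend $x$ to a point $x_j'$ of $Q\cup\{\fq_0\}$ by $t_{\fq_0}\mapsto u^j$, and then to a point $x_j$ of $Q\cup\{\fq_0,\fq\}$ by $t_\fq\mapsto u^{2j}$. These points are generic for large $j$. By (\ref{comm}), every cocycle $y_j$ with values in $U_{x_j}$ satisfies
\begin{equation}\label{first order} y_j(\sigma)=({\rm unit})\cdot u^j\cdot y_j(\phi).\end{equation}
Limits of such cocycles therefore vanish at $\sigma$. All limit cocycles also vanish at $\sigma_{\fq_0}$, by (\ref{comm}) and because $\phi_{\fq_0}$ acts in the limit as $\lambda^{\pm1}$. Thus all limit cocycles come from $Q$.

Lemma \ref{limit} now shows that, for large $j$ and every constituent $U$, the dimensions of $\cY(U,x_j)$ and $\cY(U,x'_j)$ are at most that of $\cY(U,x)$. By minimality they are equal to it, and then (\ref{gw}) gives $\dim\cX(U,x_j')=\dim\cX(U,x)$. After passing to a subsequence, $\cY(U,x)$ is therefore spanned by limits of cocycles $y_j$ with classes in $\cY(U,x_j)$, and $\cX(U,x)$ by limits of cocycles $\xi_j$ with classes in $\cX(U,x'_j)$.

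The modules $U'_{x_j'}$ and $U_{x_j}$ are dual modulo $u^{2j}$, so we can apply reciprocity to $\xi_j$ and $y_j$ modulo $u^{2j}$. The local term at $\infty$ is zero. The terms at $\Sigma$ are killed by a fixed power $u^c$, by Lemma \ref{limit}(ii). The same holds at $Q\cup\{\fq_0\}$, since at each of these primes inertia or Frobenius acts as a scalar that stays away from $1$. Hence $u^c\langle\xi_j(\phi),y_j(\sigma)\rangle\equiv0$ modulo $u^{2j}$. By (\ref{first order}),
\[ \langle\xi_j(\phi),y_j(\phi)\rangle\equiv0\pmod{u^{j-c}}.\]
In the limit, the form (\ref{form}) vanishes. This is a contradiction.
\end{proof}

\subsection{Poles in characteristic zero}

We use the following observation.
\begin{itemize}
\item[($*$)] Let $\delta(\mathbf t,t)$ be a power series over $B$, with $B$ of characteristic zero, such that $\delta(x,0)=0$ and $\delta(\mathbf t,0)\ne0$. If $b_j\to0$ in $B$, then for large $j$ there are zeros $(x_j,b_j)$ of $\delta$ with $x_j\to x$, all defined over one finite extension.
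\end{itemize}
To see this, restrict to a line through $x$ on which $\delta(\mathbf t,0)$ is not zero. The Newton polygon gives zeros of bounded degree that tend to $x$, and $L$ has only finitely many extensions of bounded degree.

\begin{proposition}\label{char0} For every $Q$, the element $\delta_Q$ is a unit times a power of $\varpi$.
\end{proposition}

\begin{proof} Suppose that this fails for $Q_0$. Since $R_{Q_0}[1/p]$ is a Jacobson ring and no variable divides $\delta_{Q_0}$, there is a ramified zero of $\delta_{Q_0}$ in characteristic zero. Adjoin any auxiliary prime $\fq_0$, with variable $t_0$. By Lemma \ref{spec} and ($*$), the new denominator has a ramified zero with $t_0=\alpha^{p^j}-1$ for all large $j$.

At the origin we have $\cY(0)=0$. Indeed, a class in $\cY(0)$ comes from $H^1(G_\Sigma,W)\otimes K$ by (\ref{comm}). It is locally trivial because $H^0(\QQ_v,W)=0$, and so it vanishes by (H$_3$). By Lemma \ref{limit}, for large $j$ there is also a ramified point $x'$ with $t_0=\alpha^{p^j}-1$ and $\cY(x')=0$. Fix such a $j$ and replace $\tau$ by $\tau^{p^j}$.

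Call $(Q,x,x')$ a \emph{configuration} if $\fq_0\in Q$, if $x$ and $x'$ are ramified points of characteristic zero on the hyperplane $t_0=\alpha-1$, and if $x(\delta_Q)=0$ and $\cY(x')=0$. We have shown that configurations exist. Choose one with $\dim\cY(x)$ minimal.

By Lemma \ref{supp}(i) and (\ref{gw}) there are non-zero classes $y\in\cY(x)$, $\xi\in\cX(x)$ and $\xi'\in\cX(x')$. At any point of the hyperplane, the element $g_0:=\sigma_{\fq_0}\tau$ has $1$ as a simple eigenvalue on both representations. Write $\pi$ for the projection to its one-dimensional space of coinvariants. For $g\in\bK$ we have $\pi y(gg_0)=\pi y(g)+\pi y(g_0)$, and $\pi\circ y$ is a non-zero homomorphism on $\bK$ by Lemma \ref{span}. The same is true of $\xi$ and $\xi'$. As $L$ has characteristic zero, we can choose $g\in\bK$ so that $\pi y(gg_0)$, $\pi\xi(gg_0)$ and $\pi\xi'(gg_0)$ are all non-zero. Adjoin a prime $\fq$ with Frobenius $gg_0$, and write $\phi$, $\sigma$, $t$ and $\delta$ for $\phi_\fq$, $\sigma_\fq$, $t_\fq$ and $\delta_{Q\cup\{\fq\}}$.

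We claim that, for points $x_j$ with $x_j(t)\neq0$ defined over one finite extension, the following hold for large $j$.
\begin{itemize}
\item[(a)] If $x_j\to(x',0)$, then $\cY(x_j)=0$.
\item[(b)] If $x_j\to(x,0)$ and each $x_j$ lies on the hyperplane, then $\dim\cY(x_j)<\dim\cY(x)$.
\end{itemize}
Let $y_\infty$ be a limit of cocycles $y_j$ with classes in $\cY(x_j)$. In case (b), reciprocity gives $\langle\xi(\phi),y_\infty(\sigma)\rangle=0$. The vector $y_\infty(\sigma)$ is fixed by $\phi$, and $\pi\xi(\phi)\ne0$. Hence $y_\infty(\sigma)=0$ and $y_\infty$ lies in $\cY(x)$. In case (a) the same argument with $\xi'$ shows that $y_\infty$ lies in $\cY(x')=0$, so (a) follows from Lemma \ref{limit}. In case (b), applying $\pi$ to (\ref{comm}) gives $x_j(t)\cdot\pi y_j(\phi)=0$. Thus $\pi y_\infty(\phi)=0$. Since $\pi y(\phi)\ne0$, all limits lie in a proper subspace of $\cY(x)$, and (b) follows.

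Now $\delta(x',0)\ne0$. Otherwise ($*$) would give ramified zeros of $\delta$ tending to $(x',0)$, contrary to (a) and Lemma \ref{supp}(i). On the other hand $\delta(x,0)=0$ by Lemma \ref{spec}. We can therefore apply ($*$) to the restriction of $\delta$ to the hyperplane, and obtain ramified zeros on the hyperplane that tend to $(x,0)$. Take one of these close to $(x,0)$, together with a point $(x',b)$ with $b\ne0$ small. By (a) and (b) they form a configuration that contradicts minimality.
\end{proof}

\subsection{The proof of Theorem \ref{es}}

By Propositions \ref{charp} and \ref{char0} there is a set $Q$ for which $\delta_Q$ is a unit. By Lemma \ref{spec}, $\delta_\emptyset$ is then a unit, so $\mathfrak c_\emptyset$ is an integral ideal. Since $e_\infty$ divides $2$, this gives the stated inequality.\qed

\section{Galois cohomology in higher weight}\label{sec weight}

\subsection{Notation and hypotheses}

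In this section $k\ge6$ is a fixed even integer, and implied constants depend only on $k$.

Let $N$ be a multiple of $3$, and let $Y(N)$ be the moduli scheme over $\QQ$ of elliptic curves $E$ with a basis $e_1,e_2$ of $E[N]$. Let $G$ be a subgroup of $\GL_2(\ZZ/N)$ that is trivial modulo $3$, and let $\nu$ be its index. The curve $Y:=Y(N)/G$ carries a universal elliptic curve. It need not be geometrically connected. We set $\overline Y:=Y\times_\QQ\overline\QQ$.

Let $\bS$ be the $(k-2)$-nd symmetric power of the integral relative $H^1$ of the universal curve, and $\bS_p$ its $p$-adic version. Let $V_\QQ$ be the image of $H^1_c(Y(\CC),\bS)\otimes\QQ$ in $H^1(Y(\CC),\bS)\otimes\QQ$. For $p$ dividing $N$ we obtain a representation $V_p:=V_\QQ\otimes\QQ_p(k-1)$ of $G_N$. We write $T_p^0$ for the intersection of $V_p$ with the image of $H^1(\overline Y,\bS_p(k-1))$. Finally, let $S$ be the space of $\QQ$-rational cusp forms of weight $k$ on $Y$. Its dimension $\rho$ is $O(\nu)$, and $\dim V_\QQ=2\rho$.

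\subsection{Statement of the main result}

\begin{theorem}\label{weight} For each prime $p$ dividing $N$, let $T_p$ be a $G_N$-stable lattice with $T_p^0\subseteq T_p\subseteq N^{-k}T_p^0$. Then
\[ \prod_{p\mid N}\#H^2(G_N,T_p)\le N^{O(\nu)}.\]
\end{theorem}

\subsection{Kato's zeta elements}

After extending coefficients, Hecke correspondences decompose the motive with realizations $V_\QQ$, $V_p(1-k)$ and $S$ as a direct sum of $\rho$ motives of newforms $h$ of weight $k$ and level dividing $N^2$ (see \cite{scholl}). We follow the conventions of \cite{kato}, and write $h^\ast$ for the complex conjugate form.

Let $\cL$ be the operator that acts on the summand for $h$ as $L_N(h^\ast,1)$, the $L$-value without its Euler factors at the primes dividing $N$. It is invertible. Indeed $L(h^\ast,1)\ne0$ by the functional equation, and every inverse root of an Euler factor at a prime $v$ has absolute value at least $v^{(k-2)/2}>v$.

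The period map induces an isomorphism $\per^+:S\otimes\CC\to V_\QQ^+\otimes\CC$. For $\gamma\in V_\QQ^+$ we define $\omega_\gamma$ by
\[ \per^+(\omega_\gamma)=(2\pi i)^{k-2}\cL\gamma.\]
Then $\omega_\gamma$ belongs to $S$, by the rationality theorem of Manin and Shimura (see \cite[\S7]{deligne}).

We use the following results of Kato \cite{kato}. They hold for each such $h$ and every $p$ dividing $N$.
\begin{itemize}
\item[(K$_1$)] For the $p$-adic realization $V(h)$, the group $H^2(\ZZ[1/p],V(h)(k-1))$ vanishes and $H^1(\ZZ[1/p],V(h)(k-1))$ has dimension one. The dual exponential map $\exp^\ast$ is non-zero on the latter (Theorems 14.5 and 12.5(1)).
\end{itemize}
The numbers $P_v(1)$ for $V(h)(k-1)$ and $v\neq p$ are the non-zero Euler factors of $h^\ast$ at $s=1$. Hence $H^2(G_N,V_p)=0$, and $\exp^\ast:H^1(G_N,V_p)\to S\otimes\QQ_p$ is bijective. We identify $V_p^-$ with $V_\QQ^+\otimes\QQ_p$ and define an isomorphism
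\[ \zeta:V_p^-\to H^1(G_N,V_p),\qquad\exp^\ast\zeta(\gamma)=\omega_\gamma.\]
\begin{itemize}
\item[(K$_2$)] The modular symbols $\delta(h,j,\xi)$, for $1\le j\le k-1$ and $\xi\in\SL_2(\ZZ)$, generate a Galois-stable lattice $V_\cO(h)$ in $V(h)$ (\S8.3 and Theorem 13.6, the latter due to Ash and Stevens).
\item[(K$_3$)] Set $c:=1+6N^2$. For each $j$ and $\xi$ there is an Euler system for $V_\cO(h)(k-1)$ with
\[ z_1=(c^2-c^{2-j})(c^2-c^{j+2-k})\cdot\zeta(\delta(h,j,\xi)^+).\]
(See (8.1.3), Proposition 8.12 and Example 13.3 for the system, and Lemma 13.10(2) and Theorem 12.5(1) for its bottom class.)
\end{itemize}

For a $G_N$-stable lattice $T$ in $V_p$ we set
\[ \ind(T):=\#H^1(G_N,T)_{\rm tors}\cdot[H^1(G_N,T)/{\rm tors}:\zeta(T^-)],\]
where the bracket is the generalized index of two lattices.

\begin{proposition}\label{index} There is a positive integer $D_0\le N^{O(\nu)}$ such that
\[ \#H^2(G_N,T)\le|D_0|_p^{-1}\cdot\ind(T)\]
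for every $p$ dividing $N$ and every stable lattice $T$ in $V_p$.
\end{proposition}

\begin{proof} We omit $G_N$ from the notation. We first compare two lattices $T'\subseteq T$. Set $\Phi:=T/T'$, and let $I$ be the order of the cokernel of $H^1(T')\to H^1(T)$ divided by the order of its kernel. The long exact sequence and the Euler characteristic formula give
\[ \frac{\#H^2(T)}{\#H^2(T')}\le I\cdot\frac{\#H^0(\Phi)\,\#H^2(\Phi)}{\#H^1(\Phi)}=I\cdot\frac{\#H^0(\RR,\Phi)}{\#\Phi}\le|2|_p^{-\rho}\frac{I}{[T^-:T'^-]}.\]
The last quotient is $\ind(T)/\ind(T')$. The ratio $\#H^2(T)/\ind(T)$ is unchanged by scaling, so it depends on $T$ only up to the factor $|2|_p^{-\rho}$. After extending coefficients, we may therefore replace $T$ by the direct sum of the lattices $V_\cO(h)(k-1)$.

Each of these satisfies (H$_1$), by Ribet's irreducibility theorem, and (H$_3$). If (H$_2$) failed, then $\Gal(\overline\QQ/\QQ^{\rm ab})$, which acts semisimply, would have finite image. By Schur's Lemma the Lie algebra of the image of Galois would then be scalar. This is impossible, as the Hodge--Tate weights are distinct. Note also that $P_p=1$, since $V(h)(k-2)$ has no Hodge--Tate weight zero.

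By (K$_2$) we can choose $j$ and $\xi$ with $V_\cO(h)^+\subseteq\cO\cdot\delta(h,j,\xi)^+$. Theorem \ref{es} and (K$_3$) then give the required inequality for the summand, with error factor
\[ 2(c^2-c^{2-j})(c^2-c^{j+2-k})\prod_{v\mid N,\,v\ne p}P_v(1).\]
The first three factors divide, in $\ZZ[1/c]$, a positive integer of size $N^{O(1)}$ that is independent of $h$, $j$ and $p$. For each $v$, the product over all summands of the Euler factors at $v$ is a non-zero rational number that is independent of $p$ and has numerator and denominator at most $v^{O(\nu)}$. Multiplying these bounds gives $D_0$.
\end{proof}

\subsection{Integrality of the dual exponential map}

Evaluating $\omega\in S$ on the Tate curve $\mathbb G_m/q^{N\ZZ}$, with the basis $(q,\zeta_N)$, gives an expansion $\sum_{j\ge1} b_j(\omega)q^j$ with $b_j(\omega)\in\QQ(\mu_N)$. The form $\omega$ is determined by the coefficients with $j\le kN^3$.

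\begin{lemma}\label{ht} There is a positive integer $D_1\le N^{O(1)}$ such that $D_1b_j(\exp^\ast x)$ lies in $\ZZ[\mu_N]\otimes\ZZ_p$ for all $j$, all $p$ dividing $N$ and all $x\in H^1(\QQ_p,T_p)$.
\end{lemma}

\begin{proof} We may assume that $Y=Y(N)$ and $T_p=T_p^0$. In this proof `bounded' means integral after multiplication by a fixed power of $k!\,N$. Set $K:=\QQ_p(\mu_{2pN})$, fix any embedding of $\QQ(\mu_N)$ into $K$, and work on the corresponding component of $Y(N)_K$.

This component has a smooth model, which classifies symplectic isomorphisms $\ZZ/N\times\mu_N\simeq E[N]$, and the Tate curve is a $\ZZ((q))$-point of it \cite[Ch.~II]{katz}. Let $\mathcal U$ be the $(k-2)$-nd fibre power of the universal curve over this model. It is smooth of relative dimension $n:=k-1$. Let $Z$ be the Kuga--Sato compactification of its generic fibre, and consider the Hodge--Tate edge map
\[ \theta:H^n(Z_{\CC_p},\QQ_p(n))\to H^0(Z_{\CC_p},\Omega^n).\]
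It is induced by the map $\ZZ_p\to\widehat\cO^+$ on the pro-\'etale site, and so commutes with restriction to open subspaces \cite[\S3]{scholze}.

Since $Y$ is an affine curve, the Leray spectral sequence shows that an element of $(k-2)!\,T_p^0$ restricts to an integral class on $\mathcal U_{\CC_p}$. On the generic fibre of a small affine open subset of the formal completion of $\mathcal U$, the image of $H^n(\widehat\cO^+(n))$ in $\Omega^n$ is integral up to $p^n$, by \cite[Th.~8.3 and 8.7]{bms}. Evaluating on the Tate curve, we see that $b_j(\theta(T_p^0))$ is bounded.

Let $\kappa$ be the cyclotomic character. By the definition of $\exp^\ast$ in \cite[Ch.~II, \S1.2]{katolecture}, the image of $x$ in $H^1(K,B^+_{\rm dR}\otimes V_p)$ is $\log\kappa\cup\exp^\ast x$. The de Rham comparison isomorphism induces $\theta$ on the relevant graded piece (see \cite{niziol} for the agreement of its various constructions). Hence, with $a:=b_j(\exp^\ast x)\in K$, there is an element $b$ of $\CC_p$ such that
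\[ a\log\kappa(g)+(g-1)b\]
is bounded for all $g\in\Gal(\overline K/K)$.

Restrict $g$ to the Galois group of $K_\infty:=K(\mu_{p^\infty})$. By the Ax--Sen Theorem we may assume, at the cost of a factor $p^2$, that $b$ lies in the completion of $K_\infty$. The normalized trace from $K_\infty$ to $K$ preserves integrality, because it fixes or kills each root of unity. It also kills $(g-1)b$. Thus $a\log\kappa(g)$ is bounded for all $g$. The image of $\log\kappa$ is $2pN\ZZ_p$, so $a$ is bounded.
\end{proof}

\subsection{An estimate for modular symbols}

\begin{lemma}\label{small} There are a basis $\gamma_1,\dots,\gamma_\rho$ of $V_\QQ^+$ that lies in the image of $H^1(Y(\CC),\bS)$, and a positive integer $D_2\le N^{O(1)}$, such that each $D_2b_j(\omega_{\gamma_l})$ is a sum of at most $(Nj)^{O(1)}$ roots of unity in $\QQ(\mu_N)$.
\end{lemma}

\begin{proof} We first express the coefficients as values on modular symbols. We regard a form $\omega$ on $Y(N)_\CC$ as a function of $z$ in the upper half plane, by means of the curve $\CC/(\ZZ z+\ZZ)$ with basis $(z/N,1/N)$, so that $q=e^{2\pi iz/N}$. For $a$ prime to $N$ let $d_a$ be pull-back by $(E,e_1,e_2)\mapsto(E,e_1,a^{-1}e_2)$. Let $T'_a$ be the Hecke operator that acts on the summand for $h$ as the $a$-th coefficient of $h^\ast$. Then $\cL$ is the value at $s=1$ of $\sum_{(a,N)=1}T'_aa^{-s}$, and
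\[ b_j(T'_a\omega)=b_{ja}(d_a\omega)\qquad\text{if }(a,jN)=1.\]

Write $j=j_0j_1$, where $j_0$ divides a power of $N$ and $j_1$ is prime to $N$, and set $\omega':=T'_{j_1}d_{j_1}^{-1}\omega$. Then $b_j(\cL\omega)=b_{j_0}(\cL\omega')$ is the value at $s=1$ of $\sum_{(a,N)=1}b_{j_0a}(d_a\omega')a^{-s}$. Detecting the residue classes modulo $j_0N$ by additive characters gives
\[ b_j(\cL\omega)=-\frac{2\pi i}{N^2}\sum_{a\in(\ZZ/N)^\times}\ \sum_{r\bmod j_0N}e^{-2\pi ira/N}\int_{r/j_0}^{i\infty}(d_a\omega')(z)\,dz.\]
Hence $(2\pi i)^{k-2}b_j(\cL\omega)$ is the value of $\per(\omega)$ on a modular symbol $\eta_j$. After multiplication by a fixed power of $k!\,N$, this symbol is a sum of $(Nj)^{O(1)}$ terms of the following kind: a root of unity times $\{r,s\}\otimes P$, where $r$ and $s$ are cusps and $P$ is an integral binary form, all of height $(Nj)^{O(1)}$.

Complex conjugation on $Y(N)(\CC)$ exchanges the paths indexed by $(a,r)$ and $(-a,-r)$, which have the same coefficient. It commutes with $T'_{j_1}$ and $d_{j_1}$. So $\eta_j$ is invariant, and its value on $\per(\omega)$ depends only on $\per^+(\omega)$. We conclude that
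\[ b_j(\omega_\gamma)=\langle\gamma,\eta_j\rangle\qquad\text{for all }\gamma\in V_\QQ^+.\]

It remains to find small classes $\gamma$. Each component of $Y(\CC)$ is the quotient of the upper half plane by a torsion-free group $\Gamma\supseteq\Gamma(N)$. Its cosets have representatives with entries of size $N^{O(1)}$, so by Schreier's Lemma it has generators $g_i$ of size $N^{O(1)}$. The group $H^1_c(\Gamma\backslash\mathfrak H,\bS)\simeq H_1(\Gamma,\bS)$ is a quotient of the kernel of
\[ (P_i)_i\mapsto\sum_i(g_i-1)P_i.\]
This kernel is defined by $k-1$ linear equations. By Cramer's rule it is spanned over $\QQ$ by integral vectors with at most $k$ non-zero coordinates, each of size $N^{O(1)}$.

The pairing of such a cycle with $\{r,s\}\otimes P$ is an intersection number. To estimate it, write $\{r,s\}$ as a sum of edges of the Farey tessellation, by continued fractions. Represent $g_i$ by a path in the dual tree. This path crosses $N^{O(1)}$ Farey edges, each of height $N^{O(1)}$. So the intersection number is a sum of $(Nj)^{O(1)}$ terms, each of size $(Nj)^{O(1)}$ and with denominator dividing $k!$. We add to each cycle its complex conjugate, and choose a basis of $V_\QQ^+$ among the resulting classes.
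\end{proof}

\subsection{The proof of Theorem \ref{weight}}

Choose a basis $\beta_1,\dots,\beta_\rho$ of $\Hom(S,\QQ)$ among the functionals
\[ \omega\mapsto D_1D_2\cdot{\rm Tr}_{\QQ(\mu_N)/\QQ}(\zeta_N^ab_j(\omega)),\qquad j\le kN^3.\]
By Lemma \ref{small}, the matrix $(\beta_i(\omega_{\gamma_l}))_{i,l}$ has integer entries of size $N^{O(1)}$. Its determinant $\Delta$ is not zero, since $\cL$ is invertible. As $\rho\le N^{O(1)}$, Hadamard's inequality gives $|\Delta|\le N^{O(\nu)}$.

By Lemma \ref{ht}, the map $(\beta_i\circ\exp^\ast)_i$ embeds $H^1(G_N,T_p)/{\rm tors}$ into $\ZZ_p^\rho$. The classes $\gamma_l$ lie in $T_p^-$. Therefore
\[ [H^1(G_N,T_p)/{\rm tors}:\zeta(T_p^-)]\le|\Delta|_p^{-1}.\]

Let $\ell$ be a prime divisor of $N+1$. By Deligne's bound, $\Delta':=\det(1-\Fr_\ell\mid V_p)$ is a non-zero integer of size $N^{O(\nu)}$, and it is independent of $p$. The group $H^1(G_N,T_p)_{\rm tors}=H^0(G_N,V_p/T_p)$ has order at most $|\Delta'|_p^{-1}$. Proposition \ref{index} now gives
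\[ \prod_{p\mid N}\#H^2(G_N,T_p)\le|D_0\Delta\Delta'|\le N^{O(\nu)},\]
as claimed.\qed

\section{Modular Jacobians}\label{sec jac}

\subsection{Statement of the main results}

Let $N\ge2$, and let $G$ be any subgroup of $\GL_2(\ZZ/N)$, of index $\nu$. The modular curve $X_G$ is geometrically connected over the abelian field $F:=\QQ(\mu_N)^{\det G}$. We write $J$ for its Jacobian over $F$, and $s_p$ for the corank of the $p^\infty$-Selmer group of $J$ over $F$. Thus $\rank J(F)\le s_p$ for every $p$. The base change of $X_G$ to a larger abelian field is again a curve of this form, for a multiple of $N$.

\begin{definition} Let $q$ be a prime power. A subgroup of $\SL_2(\ZZ/q)$ is \emph{degenerate} if it stabilizes a cyclic subgroup of order $q$ of $(\ZZ/q)^2$, or if it fixes an element of order $q$ of $\Sym^{240}((\ZZ/q)^2)$.
\end{definition}

\begin{theorem}\label{main} Let $m$ be a divisor of $N$ that satisfies one of the following conditions.
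\begin{itemize}
\item[(a)] $G$ fixes, up to sign, an element of order $m$ of $(\ZZ/m)^2$.
\item[(b)] $F$ contains $\mu_m$, and the image of $G$ modulo $q$ is degenerate for each prime power $q$ that exactly divides $m$.
\end{itemize}
Then, with an absolute implied constant,
\[ \sum_{p\mid m}s_p\cdot\ord_p(m)\cdot\log p\ \ll\ \nu\log N.\]
\end{theorem}

\begin{corollary}\label{main cor} There is an absolute constant $C$ for which the following claims hold.
\begin{itemize}
\item[(i)] For every congruence subgroup $\Gamma$ of level $N$,
\[ \rank J_\Gamma(\QQ(\mu_N))\le C\cdot\varphi(N)\cdot\dim J_\Gamma.\]
\item[(ii)] For every $N\ge2$ and every abelian field $F$ of conductor $f$,
\[ \rank J_1(N)(F)\le C\cdot[F:\QQ]\cdot\dim J_1(N)\cdot\frac{\log Nf}{\log N}.\]
\item[(iii)] For every $G$ one has $\rank J(F)\le C\cdot[F:\QQ]\cdot\dim J\cdot\log N$.
\end{itemize}
\end{corollary}

\subsection{Preliminary observations}

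In the proof of Theorem \ref{main} we may replace $N$ by $3N$, and $G$ by the subgroup of its preimage that is trivial modulo $3$. This multiplies $\nu$ by at most $48$, preserves (a) and (b), and does not decrease $s_p$. We are then in the situation of \S\ref{sec weight}, and we take $k=242$. The Weil pairing identifies $\bS_p(k-1)$ with $\Sym^{240}(T_pE)(1)$, where $E$ is the universal curve.

\begin{lemma}\label{lattice} Let $q$ be a power of $p$ that exactly divides $m$. There is a lisse $\ZZ_p$-sheaf $\bL_p$ on $Y$ with
\[ \Sym^{240}T_pE\subseteq\bL_p\subseteq q^{-120}\Sym^{240}T_pE\]
such that $\bL_p/q$ contains the constant sheaf $\ZZ/q$.
\end{lemma}

\begin{proof} The monodromy on $E[q]$ lies in the image of $G$. If $G$ fixes $x$ up to sign, then it fixes $x^{240}$. So we can take $\bL_p=\Sym^{240}T_pE$, except when (b) holds and $G$ stabilizes a cyclic subgroup of order $q$.

In that case choose a basis $x,y$ of $T_pE$ such that $x$ generates this subgroup modulo $q$. Let $\bL_p$ be spanned by
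\[ v_i:=q^{-w_i}x^{240-i}y^i,\qquad w_i:=\max(120-i,0),\qquad 0\le i\le240.\]
Under monodromy, the coefficient of $v_j$ in the image of $v_i$ is divisible by $q^{w_j-w_i+\max(j-i,0)}$. This exponent is never negative, so $\bL_p$ is stable. It is positive if $i=120$ and $j\ne120$. Modulo $q$, the vector $v_{120}$ is therefore multiplied by the $120$-th power of the determinant, which is $1$.
\end{proof}

We call a finite $G_N$-module $A$ \emph{small} if both $\#A$ and $\#H^1(G_N,A)$ are at most $N^{O(\nu)}$. By the long exact sequence, submodules and extensions of small modules are small. We use this only a bounded number of times.

\begin{lemma}\label{abelian} The following modules are small.
\begin{itemize}
\item[(i)] The permutation module over $\ZZ/m$ on the cusps of $\overline Y$.
\item[(ii)] The module induced from a $G_{F,N}$-module $A$ that is killed by $m$, provided that each $p$-part of $A$, viewed as a $\pi_1(Y)$-module, is a subquotient of $\bL_p\otimes\QQ$ or of $\bL_p(1)\otimes\QQ$.
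\end{itemize}
\end{lemma}

\begin{proof} Let $F'$ be a subfield of $\QQ(\mu_N)$ of degree $d$. Its discriminant is at most $N^d$, so its narrow class number is at most $N^{O(d)}$. For a place $w$ above a prime $\ell$, the local units modulo $m$-th powers have order at most $\ell^{2[F'_w:\QQ_\ell]}|m|_w^{-1}$. Class field theory therefore gives
\begin{equation}\label{cft} \#\Hom(G_{F',N},\ZZ/m)\le N^{O(d)}.\end{equation}
There are at most $\nu$ cusps and they are defined over $\QQ(\mu_N)$. So claim (i) follows from (\ref{cft}) and Shapiro's Lemma.

To prove claim (ii), choose a cusp whose residue field $F_0$ satisfies $[F_0(\mu_m):F_0]\le2$. In case (b) any cusp will do. In case (a), take one at which the distinguished point of order $m$ lies in the subgroup $\mu_m$ of the Tate curve. Then $F':=F_0(\mu_m)$ has degree at most $2\nu$.

The decomposition group at this cusp surjects onto $G_{F_0,N}$. It preserves a flag in $\bL_p\otimes\QQ$ with graded pieces $\QQ_p(i)$. Hence, over $F'$, the module $A$ has a filtration with at most $241$ graded pieces, each a submodule of $\ZZ/m$ with trivial action. By (\ref{cft}), $\#H^1(G_{F',N},A)\le N^{O(\nu)}$. The kernel of restriction from $F$ to $F'$ has order at most $(\#A)^{[F':F]}\le m^{O(\nu)}$. This proves the claim.
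\end{proof}

\subsection{The proof of Theorem \ref{main}}

Let $\mathcal A$ be the Weil restriction of $J$ to $\QQ$. The group $H^1(G_N,\mathcal A[p^a])$ surjects onto the $p^a$-torsion of $H^1(G_N,\mathcal A[p^\infty])$, and the latter group contains the Selmer group. Hence
\[ \prod_{p\mid m}p^{s_p\ord_p(m)}\le\#H^1(G_N,\mathcal A[m]),\]
and it is enough to prove that $\mathcal A[m]$ is small.

Set $\bL:=\prod_{p\mid m}\bL_p$ and $M:=H^1(\overline Y,\bL(1))$. Since $\overline Y$ is affine, $M/m=H^1(\overline Y,\bL(1)/m)$. Lemma \ref{lattice} gives an embedding $\mu_m\to\bL(1)/m$, and hence a map
\[ \mathcal A[m]\subseteq H^1(\overline Y,\mu_m)\to M/m.\]
Its kernel is a subquotient of the group of global sections over $\overline Y$ of the cokernel of this embedding. The kernel is therefore small, by Lemma \ref{abelian}(ii). So it suffices to show that $M/m$ is small.

Let $T=\prod_pT_p$ be the intersection of $M/M_{\rm tors}$ with $\prod_{p\mid m}V_p$, and let $P$ be the quotient of $M/M_{\rm tors}$ by $T$. Both are torsion-free. Thus $M/m$ has a filtration with graded pieces $M_{\rm tors}/m$, $T/m$ and $P/m$. We treat these in turn.

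We have $M_{\rm tors}=H^0(\overline Y,\bL(1)\otimes\QQ/\ZZ)$, so $M_{\rm tors}/m$ is small by Lemma \ref{abelian}(ii).

The lattices $T_p$ satisfy the hypothesis of Theorem \ref{weight}, so $\#H^2(G_N,T)\le N^{O(\nu)}$. Also $\#H^3(G_N,T)\le2^{O(\nu)}$. Hence $\#H^2(G_N,T/m)\le N^{O(\nu)}$, and the Euler characteristic formula shows that $T/m$ is small.

Finally, consider the exact sequence
\[ M\to\bigoplus_{\text{cusps }c}\bL_{I_c}\to H^2_c(\overline Y,\bL(1))\to0,\]
where $I_c$ is the geometric inertia group at $c$. The torsion-free quotient of the middle term is the permutation lattice $\Pi$ on the cusps. The sequence embeds $P$ into $\Pi$, and $\Pi/P$ is a quotient of $H^2_c(\overline Y,\bL(1))$, which is induced from the geometric coinvariants of $\bL$. In the exact sequence
\[ 0\to(\Pi/P)[m]\to P/m\to\Pi/m\]
the outer terms are small by Lemma \ref{abelian}. Hence $P/m$ is small, and the theorem follows.\qed

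\subsection{Degenerate quotients of congruence subgroups}

The next result shows that condition (b) can always be met with a large $m$. It is in the spirit of the approximation theorem of Finis and Lapid \cite{fl}.

\begin{proposition}\label{group} Let $\Gamma$ be a congruence subgroup of level $N$. There is a divisor $m$ of $N$, with $\log N\ll\log2m$, such that $\Gamma$ is degenerate modulo each prime power that exactly divides $m$.
\end{proposition}

We use two classical facts for $p\ge5$. By Dickson's classification, a subgroup of $\SL_2(\FF_p)$ of order prime to $p$ normalizes a Cartan subgroup or has order dividing $240$. In either case it fixes a non-zero binary form of degree $240$. Any other proper subgroup stabilizes a line. Secondly, an element of order $p$ of $\SL_2(\FF_p)$ has no lift of order $p$ modulo $p^2$, and no proper closed subgroup of $\SL_2(\ZZ_p)$ surjects onto ${\rm PSL}_2(\FF_p)$ \cite[Ch.~IV, \S3.4]{serre}.

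Write $K_j$ for the principal congruence subgroup of level $p^j$ in $\SL_2(\ZZ_p)$.

\begin{lemma}\label{local group} Let $p$ be any prime and $a\ge1$. A closed subgroup $H$ of $\SL_2(\ZZ_p)$ that is not degenerate modulo $p^a$ contains $K_j$ for some $j=O(a)$.
\end{lemma}

\begin{proof} Let $H_1$ be the subgroup of elements of $H$ that are congruent to $1$ modulo $2p$. Suppose that $H_1\subseteq K_{a+2}$. If $p\le3$, then the image of $H$ modulo $p^a$ has order dividing $48$, and it fixes the product of the translates of a primitive linear form. If $p\ge5$, then this image has order prime to $p$, and a fixed form modulo $p$ lifts by averaging. Both conclusions contradict the hypothesis. Hence $H$ contains $\exp(p^bX)$ for some primitive $X\in\mathfrak{sl}_2(\ZZ_p)$ and some $b\le a+1$.

Next we claim that no primitive $X'\in\mathfrak{sl}_2(\ZZ_p)$ satisfies $gX'g^{-1}\equiv\lambda(g)X'$ modulo $p^{4a}$, with scalars $\lambda(g)$, for all $g\in H$. If $p^a$ divided $\det X'$, then the image of $X'$ modulo $p^a$ would be a stable cyclic subgroup of order $p^a$. Otherwise, taking determinants gives $\lambda(g)^2\equiv1$ modulo $p^{3a}$. The quadratic form $v\mapsto\det(v,X'v)$ is a primitive form or twice one, and the square of this primitive form would be fixed modulo $p^a$. In both cases $H$ would be degenerate, which proves the claim.

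Let $\Lambda$ be the span of the $H$-conjugates of $X$, and let $1,p^{e},p^{e'}$ be its elementary divisors in $\mathfrak{sl}_2(\ZZ_p)$, with $e\le e'\le\infty$. The claim gives $e<4a$. The coordinate functional that corresponds to $p^{e'}$ is an eigenvector for $H$ modulo $p^{e'-e}$. The trace form is perfect up to a factor $2$, so the claim also gives $e'-e\le4a$. Thus $\Lambda$ contains $p^{8a}\mathfrak{sl}_2(\ZZ_p)$.

Let $j\ge20a$ and $Z\in\mathfrak{sl}_2(\ZZ_p)$. Write $p^{8a}Z=\sum c_iX_i$, where $c_i\in\ZZ_p$ and the $X_i$ are conjugates of $X$. Then $\prod_i\exp(p^{j-8a}c_iX_i)$ lies in $H$ and is congruent to $1+p^jZ$ modulo $p^{j+1}$. So $H\cap K_j$ surjects onto $K_j/K_{j+1}$ for all $j\ge20a$, and $H$ contains $K_{20a}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}] Let $a_p\ge0$ be the largest integer at most $\ord_p(N)$ such that $\Gamma$ is degenerate modulo $p^{a_p}$, and set $m:=\prod_pp^{a_p}$. It is enough to show that $\ord_p(N)=O(a_p+1)$ for all $p$, and that $a_p\ge1$ if $p\ge7$ divides $N$. We may assume that $a_p<\ord_p(N)$.

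Let $\widehat\Gamma$ be the closure of $\Gamma$ in $\SL_2(\widehat\ZZ)$. Let $H$ be its projection to $\SL_2(\ZZ_p)$, and $H'$ its intersection with that factor. By Goursat's Lemma, $H/H'$ is a subquotient of $\prod_{\ell\ne p}\SL_2(\ZZ_\ell)$. The $p$-Sylow subgroups of this product are metabelian. By Lemma \ref{local group}, $H$ contains $K_j$ with $j=O(a_p+1)$. Hence $H'$ contains the second derived group of $K_j$, which contains $K_{4j+O(1)}$. This gives $\ord_p(N)=O(a_p+1)$.

If $a_p=0$ and $p\ge7$, then $H$ surjects onto ${\rm PSL}_2(\FF_p)$. This simple group is not a subquotient of $\SL_2(\ZZ_\ell)$ for any $\ell\ne p$. So $H'$ also surjects onto it, $H'=\SL_2(\ZZ_p)$, and $p$ does not divide $N$.
\end{proof}

\subsection{The proof of Corollary \ref{main cor}}

We may assume that $\dim J\ge1$. By Zograf's theorem \cite{zograf}, a congruence subgroup of ${\rm PSL}_2(\ZZ)$ of genus $g$ has index less than $128(g+1)$. Hence $\nu\ll[F:\QQ]\cdot\dim J$, and Theorem \ref{main} gives
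\[ \rank J(F)\cdot\log m\ll[F:\QQ]\cdot\dim J\cdot\log N.\]

For claim (iii), pass to level $3N$ and to the subgroup that is trivial modulo $3$. This multiplies $\nu$ by at most $48$, and Theorem \ref{main}(a) then applies with $m=3$.

For claim (ii), take the subgroup of $\GL_2(\ZZ/Nf)$ that fixes a vector of order $N$ modulo $N$ and whose determinant fixes $F$. Then apply condition (a) with $m=N$.

For claim (i), take $G$ to be the image of $\Gamma$ in $\SL_2(\ZZ/N)$, so that $F=\QQ(\mu_N)$. Let $m$ be given by Proposition \ref{group}. If $m>1$, then condition (b) holds and $\log N\ll\log m$. If $m=1$, then $N$ is bounded and we use claim (iii).\qed

\end{document}
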